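# Sharp volume bounds for Gorenstein Fano fourfolds and for Fano varieties of Picard number one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak Fano fourfold with Gorenstein canonical singularities satisfies $(-K_X)^4\le3528$, with equality exactly when its anticanonical model is $\mathbb P(1,1,12,28,42)$. This removes the hypotheses of $\mathbb Q$-factoriality and Picard number one from a theorem of Bie and Yu. For $\mathbb Q$-factorial klt Fano varieties of Picard number one, we find the sharp volume bound and its unique extremal variety in every dimension $n\ge4$ and for every Gorenstein index. We also show that every canonical weak Fano fourfold has volume less than $141975$.

## 1. Introduction

We work over $\mathbb C$. A projective klt variety $X$ is *Fano* if $-K_X$ is ample, and *weak Fano* if $-K_X$ is nef and big.

### Previous results

In dimension three, the sharp bound for canonical singularities is $72$. It is due to Prokhorov [Pr] in the Gorenstein case, Jiang–Liu–Liu [JLL] in Picard number one, and Jiang–Zhang–Zou [JZZ] in general.

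In dimension four, Bie and Yu [BY, Theorem 1.2] proved $(-K_X)^4\le3528$ for Gorenstein canonical Fano fourfolds that are **$\mathbb Q$-factorial of Picard number one**. Equality holds only for $\mathbb P(1,1,12,28,42)$. They ask whether the bound holds for arbitrary Picard number [BY, §10]. For general canonical Fano fourfolds, the only explicit bound I know is Birkar's [Bi], which is extremely large.

In arbitrary dimension, sharp bounds of this kind were known for toric varieties, by work of Nill [Ni], Balletti–Kasprzyk–Nill [BKN] and Bäuerle [Bä]. For $\varepsilon$-lc Fano $n$-folds, Bie–Du–Yu [BDY] obtained the bound $C_n\varepsilon^{-(2^n-n-1)}$, with a non-explicit constant $C_n$.

### New results

**Theorem A.** *Let $X$ be a weak Fano fourfold with Gorenstein canonical singularities. Then*
$$(-K_X)^4\le 3528,$$
*with equality if and only if the anticanonical model of $X$ is $\mathbb P(1,1,12,28,42)$.*

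*The same holds for every canonical weak Fano fourfold whose anticanonical model $X_0$ has a divisor $S\in|-K_{X_0}|$ with $(X_0,S)$ plt.*

This answers the question of Bie and Yu. To state the second theorem, fix an integer $\iota\ge1$ and put
$$t_0=\iota,\qquad s_k=t_{k-1}+1,\qquad t_k=t_{k-1}s_k,$$
$$\mathbb P_{n,\iota}=\mathbb P\Big(1,1,\frac{2t_{n-1}}{s_{n-1}},\dots,\frac{2t_{n-1}}{s_1}\Big).$$
For $\iota=1$, the $s_k$ form Sylvester's sequence $2,3,7,43,\dots$

**Theorem B.** *Let $X$ be a $\mathbb Q$-factorial klt Fano variety of dimension $n\ge3$ and Picard number one, with $\iota K_X$ Cartier. Assume $(n,\iota)\ne(3,1)$. Then*
$$(-K_X)^n\le \frac{2\,t_{n-1}^2}{\iota^{\,n+1}},$$
*with equality if and only if $X\simeq\mathbb P_{n,\iota}$.*

The theorem of Bie and Yu is the case $(n,\iota)=(4,1)$. The toric case is due to Nill and Bäuerle, and the excluded case is covered by [Pr]. For example, the sharp bound for $(n,\iota)=(5,1)$ is $2\cdot1806^2$.

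**Theorem C.** *Every weak Fano fourfold with canonical singularities satisfies $(-K_X)^4<141975$.*

I do not expect Theorem C to be sharp. I also do not prove Theorem B for higher Picard number, beyond the case covered by Theorem A.

### Method

Let $\lambda_1\ge\dots\ge\lambda_n$ be the Harder–Narasimhan slopes of $T_X$, normalized to have sum one. The main new tool is the inequality
$$\ell\,\lambda_1\cdots\lambda_j\le1,$$
where $\ell$ is the degree of a leaf of the Harder–Narasimhan foliation of rank $j<n$. It is a sharp relative version of the jet estimates of Lyu–Zhang [LZ] and Bie–Yu [BY, §3].

For Gorenstein $X$ as in Theorem B, it gives $\lambda_1\cdots\lambda_j\le\lambda_{j+1}+\dots+\lambda_n$. These are the inequalities that Averkov [Av] found for lattice simplices. For fourfolds of higher Picard number, we pass to Mori fibre spaces, as in [JZZ], and average their curve classes.

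## 2. Conventions

Let $X$ be a normal $\mathbb Q$-factorial projective variety.

**Slopes.** A class $\alpha\in N_1(X)_{\mathbb Q}$ is *movable* if it is nonnegative on effective divisors. Put $\deg_\alpha\mathcal E=c_1(\mathcal E)\cdot\alpha$. Harder–Narasimhan (HN) filtrations with respect to $\alpha$ exist, and reflexive tensor products of semistable sheaves are semistable [GKP].

The *slopes* of a sheaf are the slopes of its HN quotients, repeated according to rank and listed in nonincreasing order. An index $j$ is a *break* if the $j$-th slope exceeds the next one.

On a resolution $\pi:Y\to X$, put $D\cdot\alpha=\pi_*D\cdot\alpha$. This is a movable class on $Y$. Saturated subsheaves of $T_X$ and $T_Y$ correspond and have the same degrees.

**Foliations.** An *algebraic foliation* $\mathcal F\subset T_X$ is the saturated relative tangent sheaf of a dominant rational map $X\dashrightarrow T$, where $\mathbb C(T)$ is algebraically closed in $\mathbb C(X)$. The *hull* of a family of subsheaves is the smallest algebraic foliation containing them. It is defined by their field of common rational first integrals.

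Using the Hilbert scheme, we take $T$ smooth and projective, with a flat family $p:U\to T$ of leaf closures, $U\subset X\times T$. A *model* of $\mathcal F$ is a resolution $Y\to U$ such that the birational morphism $\pi:Y\to X$ has simple normal crossing (snc) exceptional divisor. We may always blow up $Y$ further. We write $q:Y\to T$ for the induced map, $G$ for its general fibre, and $\mathcal F_Y$ for the foliation on $Y$.

We use two general facts.

**(F1)** *A term $\mathcal F$ of the HN filtration of $T_X$ whose slopes are all positive is an algebraic foliation.* It is closed under brackets because $2\mu_{\min}(\mathcal F)>\mu_{\max}(T_X/\mathcal F)$. It is then algebraic by Campana–Păun [CP, Theorem 1.1].

**(F2)** *If $D$ is nef and big, $E\ge0$, and $\operatorname{vol}(D-E)=\operatorname{vol}(D)$, then $E=0$* [FKL, Theorem A].

## 3. The degree of a leaf

**Proposition 3.1.** *Let $X$ be as in §2, of dimension $n$, and let $H$ be a $\mathbb Q$-divisor.*

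*(a) Suppose that $H$ is nef and big, $\alpha$ is movable, $H\cdot\alpha=1$, and the slopes $\lambda_i$ of $T_X$ are positive. Then $H^n\lambda_1\cdots\lambda_n\le(1+1/n)^n$.*

*(b) Suppose that $H$ is ample and $\alpha=H^{n-1}/H^n$. Let $\mathcal F$ be an algebraic foliation of rank $j$, with $0<j<n$ and with positive slopes $\mu=(\mu_1,\dots,\mu_j)$. Put $L=\pi^*H|_G$ and $\ell=L^j$. Then*
$$\ell\,\mu_1\cdots\mu_j\le1 .$$

*(c) Suppose that equality holds in (b) and that $G$ is very general. Let $c\in(0,1)$ be rational. Then there are a point $x'\in G$ outside the exceptional locus, analytic coordinates $w_1,\dots,w_j$ at $x'$, a divisible integer $m>0$, and sections $f_i\in H^0(G,mL)$ with*
$$f_i=w_i^{cm/\mu_i}+(\text{terms of weight}>cm).$$
*Here the monomial $w^\gamma$ has weight $\gamma\cdot\mu$.*

Part (a) is the volume estimate of [BY, Theorem 3.2], for an arbitrary movable class.

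*Proof.* We treat (a) and (b) together. In (a), take $T$ to be a point, $U=X$, $\mathcal F=T_X$, $j=n$, $\mu=\lambda$ and $\ell=H^n$.

For large divisible $m$, the sheaf $\mathcal E_m=p_*\mathcal O_U(mH)$ is locally free. Its fibre is $W_m=H^0(U_t,mH)$, of dimension $N_m\sim\ell m^j/j!$.

**Step 1: the Taylor filtration.** Work on the open set where $\mathcal F_Y$ is a subbundle of $T_Y$. Its complement has codimension at least two.

Let $(e_a)$ be a local frame of $\mathcal E_m$ on $T$. In a local trivialization of $m\pi^*H$, evaluation turns $e_a$ into a function $h_a$ on $Y$. Let $\mathcal K_k\subset q^*\mathcal E_m$ consist of the sections $\sum g_ae_a$ such that
$$\sum_a g_a\,v_1\cdots v_i(h_a)=0\qquad\text{for all } 0\le i<k \text{ and all } v_1,\dots,v_i\in\mathcal F_Y .$$
This does not depend on the trivialization, by the Leibniz rule. It does not depend on the frame, because $\mathcal F_Y$ kills functions from $T$. The derivatives of order $k$ give an embedding
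$$\mathcal K_k/\mathcal K_{k+1}\hookrightarrow \operatorname{Sym}^k\mathcal F_Y^*\otimes\mathcal O(m\pi^*H).\tag{1}$$

At a general point $x$, lying on a fibre $G$, the fibre of $\mathcal K_k$ is the space of sections in $W_m$ that vanish to order at least $k$ at $x\in G$. The map (1) takes the Taylor term of degree $k$. In particular, $\mathcal K_k=0$ for large $k$.

**Step 2: a degree estimate.** Choose a rational frame of $\mathcal F_Y$ adapted to its HN filtration, and let $z_1,\dots,z_j$ be the dual frame. Give $z^\gamma$ the weight $\gamma\cdot\mu$.

The saturated subsheaves of $\operatorname{Sym}^k\mathcal F_Y^*$ spanned by the monomials of weight at most $\omega$ form a filtration. In codimension one, its graded piece of weight $\omega$ is a direct sum of tensor products of symmetric powers of the dual HN quotients. That piece is therefore semistable of slope $-\omega$.

Take $x$ very general. Choose analytic coordinates on $G$ at $x$ whose differentials are the $z_i$, and call them $z_i$ as well. Order exponents by increasing total degree, then by *decreasing* weight, and then lexicographically. Let $\nu(f)$ be the first exponent occurring in the Taylor series of $f$. This is a valuation, and $\Gamma_m=\nu(W_m\setminus0)$ has $N_m$ elements.

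Restrict the weight filtration to the subsheaf (1). Its piece of weight $\omega$ has slope at most $m-\omega$. The rank of that piece is the number of $\gamma\in\Gamma_m$ of total degree $k$ and weight $\omega$. Summing over $k$ and $\omega$ gives
$$\deg_\alpha q^*\mathcal E_m\le\sum_{\gamma\in\Gamma_m}(m-\gamma\cdot\mu).\tag{2}$$

Let $\Omega\subset\mathbb R^j_{\ge0}$ be the Newton–Okounkov body, that is, the closure of $\bigcup_m\Gamma_m/m$. The valuation $\nu$ has value group $\mathbb Z^j$, and $H|_{U_t}$ is big. So by [KK], $\Omega$ is a convex body of volume $\ell/j!$. Moreover, for each compact set $K\subset\operatorname{int}\Omega$,
$$mK\cap\mathbb Z^j\subset\Gamma_m\subset m\Omega\qquad(m\text{ large and divisible}).\tag{3}$$
Divide (2) by $mN_m$ and let $m\to\infty$. With $b$ the barycentre of $\Omega$, we get
$$b\cdot\mu\le1-\theta,\qquad \theta=\lim_m\frac{\deg_\alpha q^*\mathcal E_m}{mN_m}.$$

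Among convex bodies of given volume in $\mathbb R_{\geq0}^j$, the mean of $\gamma\cdot\mu$ is minimized only by a simplex $\{\gamma\ge0:\gamma\cdot\mu\le\omega\}$. This simplex has volume $\omega^j/(j!\prod\mu_i)$, and the mean on it is $j\omega/(j+1)$. Hence
$$\frac j{j+1}\Big(\ell\prod_i\mu_i\Big)^{1/j}\le b\cdot\mu\le1-\theta.\tag{4}$$
In case (a) we have $\theta=0$, which proves (a).

**Step 3: in case (b), $\theta\ge1/(j+1)$.** Put $\Theta=p_*(H^{j+1})$, a divisor class on $T$. Riemann–Roch for singular varieties [Fu, Theorem 18.3] gives
$$c_1(\mathcal E_m)=\frac{m^{j+1}}{(j+1)!}\Theta+O(m^j),\qquad\text{so}\qquad \theta=\frac{p^*\Theta\cdot H^{n-1}}{(j+1)\,\ell\,H^n}.$$

The scheme $U\times_TU$ is flat over $T$ with integral generic fibre. It is therefore a variety, of dimension $n+j$. Let $H_1,H_2$ be the two pullbacks of $H$, and put $I_k=H_1^kH_2^{n+j-k}$. Flat base change and the projection formula give
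$$I_j=I_n=\ell H^n,\qquad I_{j+1}=p^*\Theta\cdot H^{n-1}.$$
Since $H_1$ and $H_2$ are nef, the Khovanskii–Teissier inequalities [La, §1.6] give $I_{j+1}^{\,n-j}\ge I_j^{\,n-j-1}I_n$. Thus $I_{j+1}\ge\ell H^n$ and $\theta\ge1/(j+1)$. Now (4) proves (b).

**Step 4: proof of (c).** We use a toric degeneration, following an idea of Ito [It]. Equality in (4) forces $\Omega=\{\gamma\ge0:\gamma\cdot\mu\le1\}$. By (3), we can fix a divisible $m$ such that $\Gamma_m$ contains a translate
$$\gamma_0+\{\gamma\in\mathbb Z^j_{\ge0}:\gamma\cdot\mu\le cm\}.$$

For each $\gamma\in\Gamma_m$, choose $h_\gamma\in W_m$ with first term $z^\gamma$. Since $\Gamma_m$ is finite and our monomial order refines total degree, there is $d\in\mathbb Z_{>0}^j$ such that $d\cdot\gamma'>d\cdot\gamma$ whenever $\gamma\in\Gamma_m$ and $\gamma'$ comes after $\gamma$. Then, locally uniformly in $u$,
$$\varepsilon^{-d\cdot\gamma}\,h_\gamma(\varepsilon^{d_1}u_1,\dots,\varepsilon^{d_j}u_j)\longrightarrow u^\gamma\qquad(\varepsilon\to0).$$

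Consider the local ring at $u=(1,\dots,1)$, modulo the monomials in the $u_i-1$ of weight greater than $cm$. The polynomials in $u$ of weighted degree at most $cm$ span this finite-dimensional ring, and $u^{\gamma_0}$ is a unit in it. So the limits $u^\gamma$, $\gamma\in\Gamma_m$, span it. Hence so do the rescaled $h_\gamma$, for small $\varepsilon\neq0$. Take $x'=(\varepsilon^{d_1},\dots,\varepsilon^{d_j})$ and $w_i=z_i-\varepsilon^{d_i}$. ∎

**Corollary 3.2.** *Let $H$ be ample and $\alpha=H^{n-1}/H^n$. Suppose that the slopes of $T_X$ satisfy $\lambda_{n-1}>\lambda_n>0$. Then the HN term of rank $n-1$ is defined by a map to $\mathbb P^1$, and its leaf degree $\ell$ satisfies*
$$H^n\le\frac{2\ell}{\lambda_n}\le\frac2{\lambda_1\cdots\lambda_n}.$$

*Proof.* By (F1), this term is an algebraic foliation, and its base $T$ is a curve. The sheaf $T_Y/\mathcal F_Y$ embeds in $q^*T_T$. Hence $0<\lambda_nH^n\le(2-2g(T))\ell$. Now apply Proposition 3.1(b). ∎

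## 4. From slopes to the sharp bound

For $\lambda_1\ge\dots\ge\lambda_n\ge0$ with sum one, write $\tau_j=\lambda_{j+1}+\dots+\lambda_n$. Thus $\tau_0=1$. Part (a) of the next lemma is the majorization step in Soundararajan's argument on Egyptian fractions [So].

**Lemma 4.1.**

*(a) Let $x_1\ge\dots\ge x_k>0$ and $y_1,\dots,y_k>0$ have partial sums $X_i$ and $Y_i$. Suppose that $X_i\le Y_i$ for $i<k$ and $X_k\ge Y_k$. Then $\prod x_i\ge\prod y_i$, with equality only if $x=y$.*

*(b) If $0<j<n$ and $j$ is not a break of $\lambda$, then $\tau_j\ge\tau_{j-1}/2$.*

*Proof.* (a) We have
$$\sum_i\log\frac{y_i}{x_i}\le\sum_i\frac{y_i-x_i}{x_i}=\sum_{i<k}(Y_i-X_i)\Big(\frac1{x_i}-\frac1{x_{i+1}}\Big)+\frac{Y_k-X_k}{x_k}\le0 .$$
The first inequality is strict unless $x=y$.

(b) Here $\tau_{j-1}-\tau_j=\lambda_j=\lambda_{j+1}\le\tau_j$. ∎

Put $y_k=\iota/s_k$. By induction,
$$y_1+\dots+y_k=1-\frac{\iota}{t_k},\qquad y_1\cdots y_k=\frac{\iota^{k+1}}{t_k}.\tag{5}$$
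It follows that $-K_{\mathbb P_{n,\iota}}=\mathcal O(2t_{n-1}/\iota)$, and that its volume is $2t_{n-1}^2/\iota^{n+1}$. Every weight divides $2t_{n-1}$, so $\iota K_{\mathbb P_{n,\iota}}$ is Cartier. Thus $\mathbb P_{n,\iota}$ satisfies the hypotheses of Theorem B and attains the bound.

The next proposition makes no assumption on the Cartier index of $K_X$. This matters for Theorem A.

**Proposition 4.2.** *Let $X$ be a $\mathbb Q$-factorial Fano $n$-fold of Picard number one, with $n\ge3$ and $(n,\iota)\ne(3,1)$. Put $H=-K_X$ and $\alpha=H^{n-1}/H^n$. Suppose that the slopes of $T_X$ satisfy*
$$\tau_j\ge\iota/t_j\qquad(1\le j<n).$$
*Then $H^n\le2t_{n-1}^2/\iota^{n+1}$, and equality implies $X\simeq\mathbb P_{n,\iota}$.*

*Proof.* All slopes are positive, since $\lambda_n=\tau_{n-1}>0$.

Suppose first that $\lambda_{n-1}=\lambda_n$. Put $t=t_{n-2}$, so that $t\geq 6$. Compare $\lambda$ with $(y_1,\dots,y_{n-2},\frac{\iota}{2t},\frac{\iota}{2t})$. Lemma 4.1(a) gives $\prod\lambda_i\ge\iota^{n+1}/(4t^3)$. By Proposition 3.1(a),
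$$\iota^{n+1}H^n<12t^3<2t^2(t+1)^2=2t_{n-1}^2 .$$

Now suppose that $\lambda_{n-1}>\lambda_n$. Comparison with $(y_1,\dots,y_{n-1},\iota/t_{n-1})$ gives $\prod\lambda_i\ge\iota^{n+1}/t_{n-1}^2$. Corollary 3.2 then gives the bound.

Assume from now on that equality holds. Then
$$\lambda=(y_1,\dots,y_{n-1},\iota/t_{n-1}),\qquad \ell\lambda_1\cdots\lambda_{n-1}=1,\qquad H^n=2\ell/\lambda_n .$$
Let $G$ be a very general fibre of $q:Y\to\mathbb P^1$. Put $D=\pi_*G$, and let $D'$ be another general member of the pencil. Since $\rho(X)=1$ and $D\cdot H^{n-1}=\ell$, we have $D\equiv\frac{\lambda_n}2H$. For $i<n$, put $a_i=2t_{n-1}/s_i$. Then $a_iD\equiv\lambda_iH$.

**Constructing sections of $a_iD$.** Choose a rational $c<1$ such that
$$\frac{1+\lambda_i-\lambda_n}{c}<1+\lambda_i-\frac{\lambda_n}2\qquad\text{for all }i<n.\tag{6}$$
Take $x'$, $w$, $m$ and $f_1,\dots,f_{n-1}$ from Proposition 3.1(c), with $\mu=(\lambda_1,\dots,\lambda_{n-1})$. Let $\mathfrak c$ be the base ideal of these sections.

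Near $x'$, the function $\sum|f_k|$ is comparable to $\sum|w_k|^{cm/\lambda_k}$. So $x'$ is an isolated zero of $\mathfrak c$. The formula for multiplier ideals of monomial ideals [La, §9.3.C] gives
$$\mathcal J(\mathfrak c^u)_{x'}=\big(w^\gamma:\ \gamma\cdot\mu+1-\lambda_n>ucm\big).$$
Fix $i<n$ and define $u$ by $ucm=1+\lambda_i-\lambda_n$. This ideal is then generated by the monomials of weight greater than $\lambda_i$.

Put
$$M=\pi^*\big((a_i-1)D'-K_X\big)\equiv\Big(1+\lambda_i-\frac{\lambda_n}2\Big)\pi^*H .$$
The fractional part of $M$ is exceptional, so it has snc support and avoids $x'$. By (6), $M|_G-umL$ is nef and big.

Apply Nadel vanishing on $G$ to the divisor $(\lceil M\rceil-M)|_G$ together with $\mathfrak c^u$. The point $x'$ is isolated in the zero set of the resulting multiplier ideal. We therefore obtain a section of $K_G+\lceil M\rceil|_G$ whose expansion at $x'$ is
$$w_i+(\text{terms of weight}>\lambda_i).$$
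By Kawamata–Viehweg vanishing, $H^1(Y,K_Y+\lceil M\rceil)=0$. So this section lifts to a section of $K_Y+G+\lceil M\rceil$. Pushing forward gives $x_i\in H^0(X,\mathcal O_X(a_iD))$.

**Identifying $X$.** Let $x_0,x_0'\in H^0(X,\mathcal O_X(D))$ define $D$ and $D'$. On $G$, the function $x_i/(x_0')^{a_i}$ has a nonzero multiple of $w_i$ as its weighted initial form. These $n-1$ functions are therefore algebraically independent on $G$. The nonzero function $x_0/x_0'$ vanishes on $G$, so all $n$ functions are algebraically independent on $X$. Hence our sections define a dominant rational map $\varphi:X\dashrightarrow\mathbb P_{n,\iota}$.

After blowing up $Y$, we have $\pi^*D\sim_{\mathbb Q}\varphi^*\mathcal O(1)+E$ with $E\ge0$. Thus $D^n\ge\deg\varphi\cdot\mathcal O(1)^n$. On the other hand,
$$D^n=\Big(\frac{\iota}{2t_{n-1}}\Big)^nH^n=\mathcal O(1)^n.$$
So $\varphi$ is birational, and $E=0$ by (F2). Both $X$ and $\mathbb P_{n,\iota}$ are then the ample model of $\pi^*D$, so they are isomorphic. ∎

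## 5. Leaves in a Mori fibre space, and Theorem B

Let $\mathcal F$ be an algebraic foliation of rank $j$ on $X$, with $0<j<n$, and choose a model. Define an exceptional $\mathbb Q$-divisor $\Delta$ by $K_{\mathcal F_Y}+\Delta=\pi^*K_{\mathcal F}$. The following is a form of [JLL, Proposition 3.5]. We give a direct proof.

**Lemma 5.1.** *Let $E$ be a $\pi$-exceptional prime divisor that meets the general fibre $G$, with $\dim\pi(E\cap G)=j-1$. Then its coefficient $\delta$ in $\Delta$ is at least one.*

*Proof.* Let $w_1,\dots,w_{n-j}$ be a transcendence basis of $\mathbb C(T)$. By hypothesis, there are functions $f_1,\dots,f_{j-1}$, regular at the generic point of $\pi(E)$, such that $(f,w)$ restricts to a transcendence basis of $\mathbb C(E)$. Let $y$ be a uniformizer along $E$. Then $(f,y,w)$ are étale coordinates at a general point of $E$. There $\mathcal F_Y$ is generated by the $\partial_{f_i}$ and $\partial_y$.

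Near the generic point of $\pi(E)$, take the index-one cover of $K_{\mathcal F}$. It is étale in codimension one. Extend $\operatorname{ord}_E$ to a valuation $v$ of its function field, with $v(y)=1$. Let $R$ be the normal local ring at the centre of $v$. Its residue field has transcendence degree $\dim\pi(E)\le n-2$.

On the cover, a generator of $\det\mathcal F$ has the form
$$h\,\partial_{f_1}\wedge\dots\wedge\partial_{f_{j-1}}\wedge y\partial_y,\qquad v(h)=\delta-1 .$$
Contracting with $df_1\wedge\dots\wedge df_{j-1}$ shows that the derivation $\xi=hy\partial_y$ is regular in codimension one. Hence $\xi(R)\subset R$.

Expand functions as Puiseux series in $y$, with coefficients algebraic over $\mathbb C(f,w)$. If $v(g)\ne0$, this gives
$$\xi g=v(g)\,hg\,(1+\text{terms of positive value}).$$

Suppose that $e=1-\delta>0$. Then $\xi$ lowers every positive value by exactly $e$. Values on $R$ are nonnegative, so each nonzero $g\in R$ has $v(g)=ke$ for some integer $k\ge0$. The elements $\xi^kg\in R$ and $k!\,e^kh^kg$ have the same residue. So the residue of $h^kg$ lies in the residue field of $R$.

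Every function of value zero is a quotient of two elements of $R$ of equal value. Thus $v$ and $R$ have the same residue field. This is impossible, since the residue field of $v$ has transcendence degree $n-1$. ∎

Now let $X\to Z$ be a $\mathbb Q$-factorial klt Mori fibre space of relative dimension $k$. The base may be a point. Put $H=-K_X$, and let $\alpha$ be the class on the contracted ray with $H\cdot\alpha=1$.

**Lemma 5.2.** *Let $0\ne\mathcal F\subsetneq T_{X/Z}$ be an algebraic foliation of rank $j$, and put $\tau=1-\deg_\alpha\mathcal F$. On a model, let $B$ be the restriction to $G$ of the reduced exceptional divisor. Put $L=\pi^*H|_G$ and $\ell=L^j$. Then:*

*(a) $L$ is nef and big, $B$ is big, and $B\cdot L^{j-1}>0$;*

*(b) $(K_G+B+(1-\tau)L)\cdot L^{j-1}\le0$;*

*(c) if $\iota K_X$ is Cartier, then $\tau\ell\ge\iota^{-j}$. In particular, $\tau>0$ always.*

*Proof.* (a) The variety $G$ maps birationally onto a subvariety of a fibre of $X\to Z$. So $L$ is nef and big.

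Let $A$ be a general very ample divisor on $T$, and put $D=\pi_*q^*A$. Since $\dim T>\dim Z$, the divisor $D$ dominates $Z$. Thus $D\equiv_ZcH$ with $c>0$. The divisor $\pi^*D-q^*A$ is effective and exceptional. Restricting it to $G$ shows that $cL$ is numerically equivalent to an effective divisor supported on $B$. This proves (a).

(b) We have $K_{\mathcal F_Y}|_G=K_G$ and $K_{\mathcal F}\equiv_Z-(1-\tau)H$. Hence $K_G+\Delta|_G+(1-\tau)L\equiv0$. By Lemma 5.1, every exceptional $E$ with $E|_G\cdot L^{j-1}\neq0$ has coefficient at least one in $\Delta$. This gives (b).

(c) Let $A_X(E)$ denote the log discrepancy. Since $K_G+L=K_{Y/X}|_G$, part (b) says that
$$\tau\ell\ge\sum_{E\text{ exceptional}}A_X(E)\,\big(E|_G\cdot L^{j-1}\big).$$
Each $A_X(E)$ is at least $1/\iota$. Each intersection number lies in $\iota^{1-j}\mathbb Z_{\ge0}$, and at least one is nonzero by (a). ∎

**Corollary 5.3.** *The slopes of $T_X$ satisfy $\lambda_k>0$ and $\lambda_i=0$ for $i>k$. The HN term of rank $k$ is $T_{X/Z}$.*

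*Proof.* Over a dense open subset of $Z$, the sheaf $T_X/T_{X/Z}$ is trivial in codimension one. Vertical divisors have degree zero. So this sheaf, if nonzero, is semistable of slope zero.

The positive part $\mathcal F^+$ of the HN filtration therefore lies in $T_{X/Z}$. It has degree at least $\deg_\alpha T_X=1$, and it is algebraic by (F1). Lemma 5.2(c) forces $\mathcal F^+=T_{X/Z}$. ∎

**Proof of Theorem B.** Take $Z$ to be a point, so that $\alpha=H^{n-1}/H^n$. All slopes are positive by Corollary 5.3. At a break $j$, Proposition 3.1(b) and Lemma 5.2(c) give
$$\lambda_1\cdots\lambda_j\le1/\ell\le\iota^j\tau_j.\tag{7}$$

Suppose that $\tau_j<\iota/t_j$ for some $j<n$, and take the least such $j$. Since $t_j\ge2t_{j-1}$, Lemma 4.1(b) shows that $j$ is a break. By Lemma 4.1(a) and (5),
$$\lambda_1\cdots\lambda_j\ge y_1\cdots y_j=\iota^{j+1}/t_j>\iota^j\tau_j .$$
This contradicts (7). So Proposition 4.2 applies, and the theorem follows. ∎

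## 6. Two pseudo-effectivity lemmas

The minimal model program does not preserve the Gorenstein property. In higher Picard number we therefore need a substitute for Lemma 5.2(c). We use the following known results.

**(Q1)** (Kawamata [Ka, Theorem 5.2].) If $X$ is a Gorenstein canonical Fano fourfold, then $|-K_X|\ne\emptyset$, and $(X,S)$ is plt for general $S\in|-K_X|$.

**(Q2)** (Kollár [Ko1, §5].) The log canonical threshold of an effective $\mathbb Q$-Cartier Weil divisor on a klt threefold does not lie in $(41/42,1)$.

**(Q3)** A klt threefold that is not canonical has a divisor over it of log discrepancy at most $12/13$ (Liu–Xiao [LX]). For surfaces, the corresponding classical bound is $2/3$.

**(Q4)** Let $W$ be a canonical Fano variety, and let $B\ne0$ be an effective Weil divisor with $-K_W\sim_{\mathbb Q}rB$. Then $r\le2$, $6$, $66$ in dimensions $1$, $2$, $3$ respectively. See [BY, Lemma 4.3] for surfaces and Jiang–Liu [JL, Theorem 1.1] for threefolds. We need the threefold case only for $\mathbb Q$-factorial $W$ of Picard number one.

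Statements (Q3) and (Q4) are used only for Theorem C.

**Lemma 6.1.** *Let $G$ be smooth and projective of dimension $j\le3$. Let $B+S$ be a reduced snc divisor, with $B$ big and $K_G+S$ pseudo-effective. Put $(g_1,g_2,g_3)=(\frac12,\frac16,\frac1{42})$. Then $K_G+B+(1-g_j)S$ is pseudo-effective.*

*Proof.* Suppose not. Then $K_G+B+bS$ is not pseudo-effective for some rational $b\in(1-g_j,1)$. The minimal model program for the dlt pair $(G,B+bS)$ ends with a Mori fibre space. Let $W$ be its general fibre.

The pair $(W,B_W+bS_W)$ is dlt, and its log canonical divisor is anti-ample. Both $B$ and $K_G+B+S$ are big, and the relative Picard number is one. So $B_W$ and $K_W+B_W+S_W$ are ample. Hence $S_W$ is ample, and
$$K_W+B_W+aS_W\equiv0\qquad\text{for some }a\in(b,1).$$

*Case 1: $\dim W=1$.* Then $\deg B_W+a\deg S_W=2$, and both degrees are positive integers. This is impossible for $\frac12<a<1$.

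*Case 2: $\dim W=2$, or $\dim W=3$ and $B_W$ is reducible.* Here $a>5/6$. The divisor $B_W$ has a stratum $C$ that is a curve. For $\dim W=3$ this holds because $W$ is $\mathbb Q$-factorial with $\rho(W)=1$.

Apply adjunction once or twice to reach $C$. Each step turns boundary coefficients $d_i$ into coefficients $(m-1+\sum k_id_i)/m\le1$, with integers $m\ge1$ and $k_i\ge0$. Since $b>\frac12$, the coefficients along $S_W$ have the form $1-(1-b)/m$. All other coefficients are *standard*, that is, equal to $1$ or to some $1-1/m$.

Replace $b$ by $a$. We obtain a boundary of degree two on $C\simeq\mathbb P^1$ whose coefficients are standard or lie in $(\frac56,1)$. At least one is of the second kind, because $S_W$ is ample. The remaining coefficients then sum to a number in $(1,\frac76)$. But each nonzero coefficient equals $\frac12$ or lies in $[\frac23,1]$, so no such sum exists.

*Case 3: $\dim W=3$ and $\Sigma=B_W$ is prime.* Adjunction gives a klt pair $(\Sigma,\Phi+bS_\Sigma)$, where
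$$\Phi=\sum_i\Big(1-\frac1{m_i}\Big)D_i,\qquad S_\Sigma=S_W|_\Sigma=\sum_i\frac{k_i}{m_i}D_i,\qquad k_i\in\mathbb Z_{\geq0} .$$
The divisor $A=-(K_\Sigma+\Phi)\sim_{\mathbb Q}aS_\Sigma$ is ample. Its coefficient along $D_i$ has denominator $m_i$. Form the orbifold cone
$$N=\operatorname{Spec}\bigoplus_{k\ge0}H^0(\Sigma,\lfloor kA\rfloor).$$
The punctured cone has multiplicity $m_i$ over $D_i$. So $S_\Sigma$ pulls back to a $\mathbb Q$-Cartier *Weil* divisor $S_N$.

For $x\ge0$ we have $-(K_\Sigma+\Phi+xS_\Sigma)\sim_{\mathbb Q}(1-x/a)A$. By the standard criterion for cones [Ko2], $N$ is klt, and $(N,xS_N)$ is lc exactly when $x\le a$ and $(\Sigma,\Phi+xS_\Sigma)$ is lc. Thus
$$\operatorname{lct}(N;S_N)\in[b,a]\subset(41/42,1),$$
contradicting (Q2). ∎

**Lemma 6.2.** *Let $G$ be smooth and projective of dimension $j\le3$. Let $B$ be a big reduced snc divisor, and let $L_0$ be a semiample $\mathbb Q$-divisor with $K_G+L_0$ pseudo-effective. Put $(g_1,g_2,g_3)=(\frac12,\frac1{18},\frac1{858})$. Then $K_G+B+(1-g_j)L_0$ is pseudo-effective.*

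*Proof.* Write $g_j=\epsilon_j/r_j$, where $(\epsilon_j)=(1,\frac13,\frac1{13})$ and $(r_j)=(2,6,66)$. Take a rational $x\in(0,\epsilon_j)$ and put $a=1-x/r_j$. It suffices to show that $K_G+xB+aL_0$ is pseudo-effective. We can then add $(1-x)B$ and let $x\to\epsilon_j$.

Suppose it is not. Choose a general $\Lambda\sim_{\mathbb Q}aL_0$ with coefficients at most $x$. All log discrepancies of $(G,xB+\Lambda)$ are at least $1-x$, and this persists under its minimal model program. By (Q3), the resulting Mori fibre space is canonical.

On its general fibre $W$, the transforms of $B$ and $L_0$ are numerically $\beta(-K_W)$ and $\kappa(-K_W)$. Since $B$ is big, (Q4) gives $\beta\ge1/r_j$. Since $K_G+L_0$ is pseudo-effective, $\kappa\ge1$. Thus $x\beta+a\kappa\ge1$. This contradicts the negativity of the log canonical divisor on $W$. ∎

## 7. Proofs of Theorems A and C

The anticanonical model $X_0$ of a canonical weak Fano fourfold is a canonical Fano fourfold of the same volume. It is Gorenstein if the original variety is.

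From now on, let $X$ be a small $\mathbb Q$-factorialization of $X_0$. Put $H=-K_X$ and $V=H^4$. We treat two cases together.

- **Case I.** There is $S\in|-K_{X_0}|$ with $(X_0,S)$ plt. By (Q1), this includes the Gorenstein case. Put $(g_0,g_1,g_2,g_3)=(1,\frac12,\frac16,\frac1{42})$.
- **Case II.** There is no further assumption. Put $(g_0,g_1,g_2,g_3)=(1,\frac12,\frac1{18},\frac1{858})$.

By [BCHM], $X$ is a Mori dream space. A *Mori model* is a birational contraction $X\dashrightarrow X'$, with $X'$ projective and $\mathbb Q$-factorial, together with an extremal contraction $X'\to Z$ of fibre type. The variety $X'$ is of Fano type. So it is klt, $-K_{X'}$ is big, and $X'\to Z$ is a Mori fibre space.

The normalized fibre class $\alpha'$ on $X'$ defines a movable class $\alpha$ on $X$, by $D\cdot\alpha=D_{X'}\cdot\alpha'$. It satisfies $H\cdot\alpha=1$. Corresponding saturated subsheaves of $T_X$ and $T_{X'}$ have the same degree. We write $\mathcal P\subset T_X$ for the foliation corresponding to $T_{X'/Z}$.

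Put $H'=-K_{X'}$. On a common resolution $\pi:Y\to X$, $\pi':Y\to X'$, the negativity lemma gives
$$\pi'^*H'-\pi^*H\ge0.\tag{8}$$

**Lemma 7.1.** *For a Mori model of relative dimension $k$, the $\alpha$-slopes of the tangent sheaf satisfy $\tau_j\ge g_j$ for $0\le j<k$.*

*Proof.* The slopes are nonnegative by Corollary 5.3, and $g_j\le g_{j-1}/2$. By Lemma 4.1(b) and induction, it suffices to treat a break $j$ with $0<j<k$.

Apply Lemma 5.2 on $X'$ to the HN term of rank $j$, using a model $Y$ that also dominates $X$. This gives $G$, a big divisor $B$, and $L=\pi'^*H'|_G$. Put $L_0=\pi^*H|_G$. By (8), $L-L_0$ is pseudo-effective.

In Case II, $L_0$ is semiample, and $K_G+L_0\sim_{\mathbb Q}K_{Y/X}|_G\ge0$. So Lemma 6.2 applies.

In Case I, the divisor $S$ is normal and connected, hence prime. Its transform on $X$ is big, so it is not contracted on $X'$. Let $S_Y$ be its strict transform on $Y$, and put $S_G=S_Y|_G$. After blowing up $Y$, the divisor $B+S_G$ is reduced and snc.

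The exceptional discrepancies of $(X_0,S)$ are integers greater than $-1$. So $K_Y+S_Y$ is linearly equivalent to an effective divisor, and the same holds for $K_G+S_G$. Thus Lemma 6.1 applies. Moreover, $L_0-S_G$ is pseudo-effective.

In both cases we conclude that $K_G+B+(1-g_j)L$ is pseudo-effective. Intersecting with $L^{j-1}$ and comparing with Lemma 5.2(b) gives $\tau_j\ge g_j$. ∎

We record one consequence of Proposition 3.1(a) and Lemma 4.1(a). Suppose that, for some movable class of $H$-degree one, the slopes of $T_X$ satisfy
$$\tau_1\ge\tfrac12,\qquad\tau_2\ge g_2,\qquad\tau_3\ge g_2/2.\tag{9}$$
Comparison with $(\frac12,\frac12-g_2,\frac{g_2}2,\frac{g_2}2)$ then gives
$$V\le\tfrac{625}{256}\cdot864<2110\ \text{ in Case I},\qquad V\le\tfrac{625}{256}\cdot5832<14239\ \text{ in Case II}.\tag{10}$$

**Lemma 7.2.** *If every Mori model has a base of positive dimension, then (10) holds.*

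*Proof.* **Step 1: a single model.** Fix a Mori model, with class $\alpha$ and foliation $\mathcal P$. Let $\mathcal A\subset T_X$ be saturated. By Corollary 5.3, we have $\deg_\alpha\mathcal A\le1$, and $\mathcal A/(\mathcal A\cap\mathcal P)$ has nonpositive degree.

Suppose that $\mathcal P\not\subset\mathcal A$, and put $e=\operatorname{rk}(\mathcal A\cap\mathcal P)$. Then $e<\operatorname{rk}\mathcal P\le3$. The degree of $\mathcal A\cap\mathcal P$ is at most the sum of the first $e$ slopes. So Lemma 7.1 gives
$$1-\deg_\alpha\mathcal A\ge g_e.\tag{11}$$

**Step 2: the hull of all the foliations $\mathcal P$ is $T_X$.** Otherwise they have a nonconstant common first integral. Its divisor of zeros $D\neq0$ on $X$ becomes vertical on every Mori model. Hence $D\cdot\alpha=0$ for every Mori model. But $-D$ is not pseudo-effective, so a $(-D)$-minimal model program ends with a Mori model satisfying $D\cdot\alpha>0$. This is a contradiction.

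**Step 3: averaging.** Choose a minimal finite family $\mathcal P_1,\dots,\mathcal P_m$ with hull $T_X$. By minimality, no member lies in the hull of the others. Let $\alpha_i$ be the corresponding classes, and put
$$\bar\alpha=\frac1m(\alpha_1+\dots+\alpha_m).$$

Let $\mathcal A$ be an algebraic foliation of rank $r\in\{1,2,3\}$. Suppose that it contains exactly $u$ of the $\mathcal P_i$. Then $u<m$.

Take any $\mathcal P_i\not\subset\mathcal A$. Starting from $\mathcal A\cap\mathcal P_i$, adjoin those $u$ foliations one at a time. By minimality, each one strictly increases the rank of the hull. The hull stays inside $\mathcal A$. Therefore $\operatorname{rk}(\mathcal A\cap\mathcal P_i)\le r-u$. By (11),
$$1-\deg_{\bar\alpha}\mathcal A\ \ge\ \frac{m-u}m\,g_{\min(r-u,2)}\ \ge\ \frac{g_{\min(r-u,2)}}{u+1}.$$
The minimum of the right side over $0\le u\le r$ is $\frac12$, $g_2$, $\frac{g_2}{2}$ for $r=1,2,3$ respectively.

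The positive part of the $\bar\alpha$-HN filtration is algebraic and has degree at least one. So it must be all of $T_X$. By (F1), every HN term is then algebraic. Hence (9) holds at every break, and it holds at the other indices by Lemma 4.1(b). This gives (10). ∎

The bounds (10) are smaller than those in Theorems A and C. So we may assume that some Mori model $X'$ has Picard number one. Its fibre class is $H'^3/H'^4$. By (8), we have $V\le H'^4$. By Lemma 7.1, the slopes of $T_{X'}$ satisfy $\tau_j\ge g_j$ for $j=1,2,3$.

**Proof of Theorem A.** In Case I, $g_j=1/t_j$ with $\iota=1$. Proposition 4.2 applies to $X'$ and gives
$$V\le H'^4\le2\cdot42^2=3528.$$

If $V=3528$, the same proposition gives $X'\simeq\mathbb P(1,1,12,28,42)$. By (8) and (F2), we have $\pi^*H=\pi'^*H'$. Taking ample models gives $X_0\simeq X'$.

Conversely, $\mathbb P(1,1,12,28,42)=\mathbb P_{4,1}$ is Gorenstein and canonical, of volume $3528$. ∎

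**Proof of Theorem C.** We are in Case II. If $\lambda_3=\lambda_4$, then (9) holds on $X'$, and so $H'^4<14239$.

Otherwise, compare $\lambda$ with $(\frac12,\frac49,\frac{70}{1287},\frac1{858})$, whose tail sums are $\frac12,\frac1{18},\frac1{858}$. Corollary 3.2 and Lemma 4.1(a) give
$$V\le H'^4\le 2\cdot2\cdot\frac94\cdot\frac{1287}{70}\cdot858=\frac{9938214}{70}<141975 .\qquad∎$$
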